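\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{exa}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\gp}{\mathbb{P}}
\newcommand{\size}[1]{\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}

\title[Integral points on the fibres of a polynomial]{Integral points on the fibres of a polynomial with at least three places at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\Z[x,y]$ be a polynomial whose general fibre is irreducible and has at least three places at infinity. Its degree and its singularities at infinity are arbitrary. We prove that, outside finitely many fibres, all but $O(N^{7/8})$ integer solutions of $|f(x,y)|\le N$ come from polynomial identities $f(\xi(t),\eta(t))=t$. This solves, for the equations $f(x,y)=t$ of this kind, the problem of Davenport, Lewis and Schinzel on Diophantine equations with a parameter. Conditions equivalent to the fact that $f$ represents a positive proportion of the integers are also given. All the results are unconditional.
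\end{abstract}

\maketitle

\section{Introduction}

This paper studies the integer solutions of $f(x,y)=n$, where $f$ is a fixed polynomial with integer coefficients and $n$ varies. When these curves have three or more places at infinity, we show that for almost every $n$ all the solutions are specializations of polynomial solutions of $f(x,y)=t$. We also determine which of these polynomials represent a set of integers of positive density. The geometric part of the proof is an inequality for valuations at infinity of the affine plane.

Suppose that a Diophantine equation depending on a parameter $t$ can be solved for every integer $t$, or for many of them. Must it have a solution in polynomials in $t$? For one unknown, the affirmative answer is a form of Hilbert's irreducibility theorem. Davenport, Lewis and Schinzel \cite{dls1,dls2} took up this problem, and its analogue for rational solutions, for several unknowns, and they treated certain norm equations and conics. Schinzel \cite{sch} continued with families of plane curves. In positive genus the problem is hard, because Siegel's theorem, applied to one fibre at a time, says neither how large the integral points are nor how many fibres have one.

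The basic families are those of the form $f(x,y)=t$. If $f$ is an irreducible binary form of degree $d\ge3$, the inequality $|f|\le N$ has about $N^{2/d}$ integer solutions, by a theorem of Mahler \cite{mah}. The number of represented integers has the same order of magnitude \cite{em}, and an asymptotic formula is known \cite{sx}. Corvaja and Zannier \cite{cz2} obtained inequalities of Thue type for certain inhomogeneous polynomials, and Xiao and Yamagishi \cite{xy} studied the values of polynomials of degree four. To our knowledge, no bound of the form $o(N)$ has been published that allows arbitrary degree and arbitrary singularities at infinity. In that generality the leading form of $f$ gives little information, since it can be a power of $x$.

We now fix the hypotheses. Throughout, $f\in\Z[x,y]$ and we assume that
\begin{equation}\tag{H}\label{H}
\begin{gathered}
\text{for general $t\in\C$, the curve $f(x,y)=t$ is irreducible}\\
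\text{and has at least three places at infinity.}
\end{gathered}
\end{equation}
The places at infinity are the points that must be added to obtain a smooth projective curve. Irreducibility is no real restriction: if it fails, $f$ is a polynomial of degree at least two in another polynomial, and it takes $O(N^{1/2})$ values in $[-N,N]$. A \emph{section} of $f$ is a curve parametrized by $t\mapsto(\xi(t),\eta(t))$, where
\[
\xi,\eta\in\Q[t]\qquad\text{and}\qquad f(\xi(t),\eta(t))=t .
\]

Our main result is Theorem \ref{count}. It says that, apart from finitely many fibres, only $O(N^{7/8})$ points of $\Z^2$ with $|f|\le N$ lie on no section. The exponent does not depend on $f$. Theorem \ref{equiv} deduces a dichotomy. Either $f$ represents $O(N^{7/8})$ integers in $[-N,N]$, or it represents a whole residue class and takes the form $x+y\,g(x,y)$ after a polynomial change of coordinates over $\Q$. In particular, the question above has an affirmative answer for all the equations $f(x,y)=t$ satisfying (\ref{H}).

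The number three in (\ref{H}) cannot be lowered in these theorems, as $x^2+y^2$ shows. We do not settle the problem of Davenport, Lewis and Schinzel for fibres with one or two places at infinity (see Remark \ref{limits}), nor for equations in which $t$ enters in a more general way.

The arithmetic tools are known. We use Schmidt's subspace theorem \cite{schmidt} in the way introduced by Corvaja and Zannier \cite{cz1}, with bases adapted to a filtration whose weights are estimated by integrating volumes, as in \cite{mr,rv}. We also use the determinant method of Bombieri and Pila \cite{bp} in the $p$-adic form of Heath-Brown \cite{hb}, together with Salberger's idea \cite{sal} of comparing the auxiliary curves attached to different moduli. Both methods need many polynomials that are small at the points to be counted.

What we add is a supply of such polynomials for every $f$ satisfying (\ref{H}). A large point of $\Z^2$ determines a valuation at infinity. The self-intersection of the divisor dual to such a valuation controls the growth of polynomials along it \cite{fj,jon,gm}. We average this divisor over the Galois group and compare its self-intersection with the growth of $f$. The boundary of $\A^2$ is a tree with unimodular intersection form, and so this comparison holds with absolute constants. Theorem \ref{valu} shows that, at each valuation, either the subspace theorem applies or the determinant method saves a fixed power of $N$.

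Two sections follow. Section \ref{sec2} is geometric; it contains three lemmas and Theorem \ref{valu}. Section \ref{sec3} proves Theorems \ref{count} and \ref{equiv}, describes the set of values when the fibres have positive genus (Corollary \ref{genus}), and ends with an example.

\section{Growth of polynomials along valuations at infinity}\label{sec2}

\subsection{The tree of valuations}

Let $\Qb\subset\C$ be the field of algebraic numbers and $G=\mathrm{Gal}(\Qb/\Q)$. Starting from $\gp^2$ over $\Qb$, blow up successively Galois orbits of points outside $\A^2$ until $f$ extends to a morphism $X\to\gp^1$. The boundary $X\setminus\A^2$ is a tree of smooth rational curves with normal crossings. Its components are permuted by $G$, and they form a basis of the unimodular lattice $\mathrm{Pic}(X)$. A \emph{boundary divisor} is a $\Q$-linear combination of them.

Write $L=\sum b_EE$ for the pull-back of the line at infinity. For each boundary component $E$, let $\check E$ be the integral boundary divisor with $\check E\cdot E=1$ and $\check E\cdot E'=0$ for the other components $E'$. Put
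\[
Z_E=\check E/b_E,\qquad \delta_E=-\mathrm{ord}_E/b_E .
\]
The coefficient of $E$ in a boundary divisor $A$ is $b_E(A\cdot Z_E)$. In particular $L\cdot Z_E=1$, and for integral $A$ we have
\begin{equation}\label{sections}
H^0(A)=\{g\in\Qb[x,y]\mid \delta_E(g)\le A\cdot Z_E\ \text{ for all }E\}.
\end{equation}
If $A$ is $G$-invariant, this space has a basis in $\Z[x,y]$.

We view the dual graph $\Gamma$ of the boundary as a compact tree of valuations. The vertex $E$ is $\mathrm{ord}_E/b_E$. The edge joining $E$ and $E'$ consists of the monomial valuations at $E\cap E'$ whose weights $a,a'\ge0$ satisfy $ab_E+a'b_{E'}=1$. For $\nu\in\Gamma$ we write $\delta_\nu=-\nu$. The line at infinity is the root $\nu_0$. We write $\mu\le\nu$ when $\mu$ lies on the segment $[\nu_0,\nu]$, and $\mu\wedge\nu$ for the infimum. We use the following facts, for which we refer to \cite[Appendix A]{fj} and \cite[Section 9]{jon}.
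\begin{itemize}
\item[(T1)] For each nonzero polynomial $g$, the function $\nu\mapsto\delta_\nu(g)$ is continuous and non-increasing on $\Gamma$.
\item[(T2)] There is a continuous, strictly decreasing function $\alpha:\Gamma\to\mathbb{R}$, the skewness, such that $\alpha(\nu_0)=1$ and $Z_E\cdot Z_{E'}=\alpha(E\wedge E')$ for all vertices $E,E'$.
\item[(T3)] Blowing up a crossing point of the boundary subdivides an edge. It does not change the set $\Gamma$ or the function $\alpha$, and it replaces each $Z_E$ by its pull-back. The points that can be made vertices by such blow-ups are dense in $\Gamma$.
\end{itemize}
When we use (T3), we blow up whole Galois orbits.

The group $G$ acts on $\Gamma$ through a finite quotient, preserving the order and $\alpha$. Denote by $\avg_\sigma$ the average over this quotient, and define
\[
\beta(\nu)=\avg_\sigma\ \alpha(\nu\wedge\sigma\nu),\qquad
\nu\sqcap\mu=\max_\sigma\ (\nu\wedge\sigma\mu),\qquad
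A_E=\avg_\sigma\ Z_{\sigma E}.
\]
The maximum is taken in the segment $[\nu_0,\nu]$. The function $\beta$ is continuous and $\beta(\nu_0)=1$. For a vertex fixed by $G$, the nefness in part (c) below is the criterion of \cite[Theorem 1]{gm} and \cite[Section 9]{jon}. We need it for Galois orbits.

\begin{lem}\label{beta}
The following statements hold.
\begin{itemize}
\item[(a)] Let $\nu'<\nu$, and let $m$ be the number of conjugates of the edge along which $[\nu',\nu]$ leaves $\nu'$. Then
\[
0<\beta(\nu')-\beta(\nu)\le(\alpha(\nu')-\alpha(\nu))/m .
\]
\item[(b)] For all $\nu,\mu\in\Gamma$, one has $\avg_\sigma\alpha(\nu\wedge\sigma\mu)=\beta(\nu\sqcap\mu)$.
\item[(c)] For all vertices $E,E'$, one has $A_E\cdot Z_{E'}=\beta(E\sqcap E')$ and $A_E^2=\beta(E)$. If $\beta(E)\ge0$, then $A_E$ is effective and nef.
\end{itemize}
\end{lem}

\begin{proof}
We first note that
\begin{equation}\label{meet}
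\nu'\le\nu\quad\Longrightarrow\quad\nu'\wedge\sigma\nu=\nu'\wedge\sigma\nu'.
\end{equation}
Indeed, both $\nu'\wedge\sigma\nu$ and $\sigma\nu'$ lie on $[\nu_0,\sigma\nu]$, and $\alpha(\nu'\wedge\sigma\nu)\ge\alpha(\nu')=\alpha(\sigma\nu')$. Hence $\nu'\wedge\sigma\nu\le\sigma\nu'$.

By (\ref{meet}), the difference in (a) is the average of $\alpha(\nu'\wedge\sigma\nu)-\alpha(\nu\wedge\sigma\nu)$. Each term lies between $0$ and $\alpha(\nu')-\alpha(\nu)$, and the term with $\sigma=1$ is positive. A term is nonzero only if $\nu\wedge\sigma\nu>\nu'$. In that case $\sigma$ fixes the edge in question, which happens for a proportion $1/m$ of the $\sigma$. This proves (a).

For (b), replace $\mu$ by a conjugate so that $\nu':=\nu\sqcap\mu$ equals $\nu\wedge\mu$. Then $\nu\wedge\sigma\mu=\nu'\wedge\sigma\mu$ for every $\sigma$, and this is $\nu'\wedge\sigma\nu'$ by (\ref{meet}).

The equalities in (c) follow from (b) and (T2). If $\beta(E)\ge0$, then $A_E\cdot Z_{E'}\ge\beta(E)\ge0$ for all $E'$, so $A_E$ is effective. It is therefore non-negative on the curves not contained in the boundary. It is non-negative on the boundary components by definition.
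\end{proof}

\subsection{Dicritical components and frames}

Let $F$ be the fibre of $X\to\gp^1$ over $\infty$. It is an integral, $G$-invariant boundary divisor. The \emph{dicritical} components $E_1,\dots,E_r$ are the boundary components with $e_i:=F\cdot E_i>0$. The general fibre has $e_1+\dots+e_r$ places at infinity, so this sum is at least $3$. Setting $w_i=e_ib_{E_i}$, we have an equality of divisors
\[
F=\sum_i e_i\check E_i=\sum_i w_iZ_{E_i}.
\]
Define
\begin{equation}\label{phi}
\phi(\nu)=\sum_i w_i\,\alpha(\nu\wedge E_i)=\sum_i w_i\,\beta(\nu\sqcap E_i).
\end{equation}
The two sums agree by Lemma \ref{beta}(b), because $w_i$ is constant on Galois orbits. At a vertex, $\phi(E)=F\cdot Z_E=F\cdot A_E$. By (T3) and continuity, $\phi(\nu)$ is the value of $\nu$ on a local equation of $F$.

In particular $\phi(E_i)=0$. As $\phi$ is strictly decreasing on $[\nu_0,E_i]$, it is positive on the rest of that segment. Thus no dicritical vertex lies above another one.

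A \emph{frame} is a tuple $(g_1,\dots,g_s)$, $s\ge2$, of linearly independent elements of $\Qb[x,y]$ whose span has a basis in $\Z[x,y]$. A \emph{fibre frame} is a tuple $(h_1,\dots,h_s)$, $s\ge2$, of elements of $\Z[x,y]$ that are linearly independent modulo $f-t$ for all but finitely many $t\in\C$. Let $\tau(s)$ be the least possible sum of the degrees of $s$ distinct monomials in two variables, so that $\tau(s)\sim\frac23s\sqrt{2s}$. We put
\[
\theta(\nu)=\inf\ \frac{1}{\tau(s)}\sum_{j=1}^s\delta_\nu(g_j),\qquad
\theta_1(\nu)=\inf\ \binom s2^{-1}\sum_{j=1}^s\delta_\nu(h_j).
\]
The first infimum is over all frames and the second over all fibre frames. The value $-\infty$ is allowed. By (T1), both functions are non-increasing on $\Gamma$.

\subsection{The main inequality}

\begin{lem}\label{bounds}
Let $\nu'\le\nu$ be points of $\Gamma$ with $\beta(\nu')\ge0$. Then:
\begin{itemize}
\item[(a)] $\theta(\nu')\le\sqrt{\beta(\nu')}$.
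\item[(b)] $\theta(\nu)\le\frac32\sqrt{\beta(\nu')}-\sqrt{\alpha(\nu')-\alpha(\nu)}$.
\item[(c)] If $\phi(\nu')>0$, then $\theta_1(\nu')\le\beta(\nu')/\phi(\nu')$.
\end{itemize}
\end{lem}

\begin{proof}
The left-hand sides are non-increasing and the right-hand sides are continuous. Approximating from below and using (T3), we may assume that $\nu'=E'$ and $\nu=E$ are vertices and that $b:=\beta(E')>0$. Put $A=A_{E'}$. By Lemma \ref{beta}, $A$ is effective and nef, and $A^2=A\cdot Z_{E'}=A\cdot Z_E=b$. Below, $m$ is a large and sufficiently divisible integer. Then $s:=h^0(mA)\sim m^2b/2$, so
\[
\tau(s)/s\sim\tfrac23m\sqrt b .
\]

Let $B$ be an effective boundary divisor and $v=B\cdot Z_E\ge0$. Let $\Lambda>0$ be such that $(A-\lambda B)\cdot L>0$ for $0\le\lambda<\Lambda$. For rational $\lambda$ in this range, the Riemann--Roch theorem gives
\[
h^0(m(A-\lambda B))\ge\tfrac12m^2(A-\lambda B)^2-O(m).
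\]
By (\ref{sections}), this is a subspace of $H^0(mA)$ on which $\delta_E\le m(b-\lambda v)$. Fix rational numbers $0=\lambda_0<\lambda_1<\dots<\lambda_k<\Lambda$, and take a basis of $H^0(mA)$ adapted to the corresponding flag. It is a frame, and the mean of $\delta_E$ over it is at most
\[
m\Big(b-\frac vb\sum_{i=1}^k(\lambda_i-\lambda_{i-1})(A-\lambda_iB)^2+o(1)\Big).
\]
Letting $m\to\infty$ and then refining the subdivision, we obtain
\begin{equation}\label{integral}
\theta(E)\le\frac{3}{2\sqrt b}\Big(b-\frac vb\int_0^\Lambda(A-\lambda B)^2\,d\lambda\Big).
\end{equation}

Statement (a) is the case $E=E'$, $B=A$, $\Lambda=1$.

For (b), we may assume that $u:=\alpha(E')-\alpha(E)$ is positive. Take $B=Z_{E'}-Z_E$. This divisor is effective, since $B\cdot Z_{E''}=\alpha(E'\wedge E'')-\alpha(E\wedge E'')\ge0$ for every vertex $E''$. Moreover
\[
B\cdot L=B\cdot A=0,\qquad B^2=-u,\qquad v=u .
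\]
With $\Lambda=\sqrt{b/u}$, the integral in (\ref{integral}) equals $\frac23b\sqrt{b/u}$, and (b) follows.

For (c), let $K$ be the divisor of $dx\wedge dy$, which is a $G$-invariant boundary divisor. Let $C\subset X$ be a smooth fibre over some $t_0\in\Q$. Since $A$ is nef and big, the Kawamata--Viehweg theorem gives $H^1(K+mA)=0$. Hence $H^0(K+F+mA)$ maps onto $H^0(C,K_C+mA|_C)$, a space of dimension at least $m\phi(E')-1$. On the other hand, $\delta_{E'}\le mb+O(1)$ on $H^0(K+F+mA)$. Letting $m$ run through the multiples of a fixed integer, we can choose $h_1,h_2,\ldots\in\Z[x,y]$, linearly independent on $C$, with
\[
\delta_{E'}(h_j)\le jb/\phi(E')+O(1).
\]
For fixed $s$, the $t\in\C$ such that $h_1,\dots,h_s$ are dependent modulo $f-t$ form a Zariski closed set. It does not contain $t_0$, so it is finite. Thus $(h_1,\dots,h_s)$ is a fibre frame, and (c) follows on letting $s\to\infty$.
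\end{proof}

The next fact is well known. We include the short proof.

\begin{lem}\label{gcd}
One has $\gcd(e_1,\dots,e_r)=1$.
\end{lem}

\begin{proof}
Let $e$ be this number. Since $F=\sum e_i\check E_i$, all the coefficients of $F$ are divisible by $e$. Let $U\subset X(\C)$ be the preimage of a small disc around $\infty$. Extracting an $e$-th root of $f$ gives an unramified cover of $U$. Now $U$ retracts onto the support of $F$, which is a connected tree of spheres. So the cover is trivial, and $1/f$ is the $e$-th power of a holomorphic function on $U$. That function is an open map, so the fibres of $f$ near $\infty$ have at least $e$ connected components. By (\ref{H}), $e=1$.
\end{proof}

We can now prove the geometric result on which the paper rests. Put $c_0=1/\sqrt{7.12}$. Since $7.12>64/9$, we have $c_0<3/8$.

\begin{teo}\label{valu}
Assume {\rm(\ref{H})}. Then every $\nu\in\Gamma$ satisfies at least one of the following conditions:
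\begin{itemize}
\item[(a)] $\theta(\nu)<0$.
\item[(b)] $\phi(\nu)>0$, $\ \theta(\nu)\le c_0\,\phi(\nu)$ and $\ \theta_1(\nu)\le\frac49\,\phi(\nu)$.
\end{itemize}
\end{teo}

\begin{proof}
Replacing $\nu$ by $\max_i(\nu\wedge E_i)$ does not change $\phi$ and does not decrease $\theta$ or $\theta_1$. So, after renumbering, we may assume that $\nu\le E_1$.

If $\beta(\nu)<0$, there is $\nu'<\nu$ with $\beta(\nu')=0$, and Lemma \ref{bounds}(b) gives (a). Assume from now on that $\beta(\nu)\ge0$. By parts (a) and (c) of Lemma \ref{bounds}, condition (b) holds whenever
\begin{equation}\label{eight}
\phi(\nu)>0\qquad\text{and}\qquad\phi(\nu)^2\ge8\beta(\nu).
\end{equation}
Put $w=\sum_iw_i$.

\emph{Suppose first that the dicritical components are not all conjugate.} We prove (\ref{eight}). Let $\nu^*=\min_j(E_1\sqcap E_j)$. No dicritical vertex lies above another one, so $\nu^*<E_1$. By (\ref{phi}), $\phi=w\beta$ on $[\nu_0,\nu^*]$. In particular $\beta(\nu^*)>0$.

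Consider the case $\nu>\nu^*$. Let $J$ be the set of indices $i$ such that some conjugate of $E_i$ is $\ge\nu$, and let $J'$ be its complement. Both are nonempty unions of Galois orbits. For $j\in J'$, put $\mu_j=\nu\sqcap E_j$. Then $\mu_j<\nu$, so $\beta(\mu_j)>0$. For a set $O$ of indices, write $w_O=\sum_{i\in O}w_i$ and $F_O=\sum_{i\in O}e_i\check E_i$. Equation (\ref{phi}) reads
\begin{equation}\label{split}
\phi(\nu)=w_J\,\beta(\nu)+\gamma,\qquad\text{where }\ \gamma=\sum_{j\in J'}w_j\,\beta(\mu_j)>0 .
\end{equation}

Let $O\subset J$ and $O'\subset J'$ be orbits. Choose $i\in O$ with $E_i\ge\nu$, and $j\in O'$. Then $E_i\sqcap E_j=\mu_j$, and Lemma \ref{beta}(c) gives
\[
F_O\cdot F_{O'}=w_Ow_{O'}\,\beta(\mu_j).
\]
This is a positive integer, and the sum of these integers over all pairs $(O,O')$ is $w_J\gamma$. We claim that $w_J\gamma\ge2$. This is clear if there are at least two pairs. Suppose there is only one. By $G$-invariance,
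\[
F_O\cdot F_{O'}=|O|\,e_i\,(\check E_i\cdot F_{O'})=|O'|\,e_j\,(F_O\cdot\check E_j).
\]
So this number is divisible by $|O|e_i$ and by $|O'|e_j$. The sum of these two divisors is at least $3$ by (\ref{H}), and the claim follows. Now (\ref{split}) gives $\phi(\nu)^2\ge4w_J\gamma\,\beta(\nu)\ge8\beta(\nu)$, which proves (\ref{eight}).

Letting $\nu$ decrease to $\nu^*$ in this inequality, we get $w^2\beta(\nu^*)\ge8$. Hence, for $\nu\le\nu^*$, we have $\phi(\nu)^2=w^2\beta(\nu)^2\ge8\beta(\nu)>0$. So (\ref{eight}) holds there too.

\emph{Suppose now that all the dicritical components are conjugate.} By Lemma \ref{gcd}, every $e_i$ equals $1$, and so $r\ge3$. By (\ref{phi}), $\phi=w\beta$ on the whole segment $[\nu_0,E_1]$. The last edge of this segment has $r$ conjugates. Let $\epsilon$ be its first edge with at least three conjugates, and let $E'$ be the lower end of $\epsilon$. Denote by $r_1$ and $r_2$ the numbers of conjugates of $E'$ and of $\epsilon$. Then
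\[
r_1\le2,\qquad r_2\ge3,\qquad r_1\mid r_2 .
\]
Put $b=\beta(E')$, which is positive because $\phi(E')>0$.

For each conjugate $\epsilon'$ of $\epsilon$, let $F_{\epsilon'}$ be the sum of the $\check E_i$ with $E_i$ above $\epsilon'$. The corresponding $w_i$ add up to $w/r_2$. If $\epsilon'\ne\epsilon$ has lower end $\sigma E'$, then (T2) gives
\[
F_\epsilon\cdot F_{\epsilon'}=(w/r_2)^2\,\alpha(E'\wedge\sigma E'),
\]
and this is an integer. As $r_2/r_1\ge2$, every conjugate of $E'$, including $E'$ itself, is the lower end of some $\epsilon'\neq\epsilon$. Summing over the conjugates of $E'$, we find that $r_1(w/r_2)^2b$ is a positive integer. Therefore $\kappa:=w\sqrt b$ satisfies
\begin{equation}\label{kappa}
\kappa^2\ge r_2^2/r_1\ge8 .
\end{equation}
If $\nu\le E'$, this gives (\ref{eight}) as before.

It remains to treat $\nu>E'$. Write $\beta(\nu)=(1-z)b$ with $0<z\le1$. Lemma \ref{beta}(a) shows that $\alpha(E')-\alpha(\nu)\ge r_2zb$. Using Lemma \ref{bounds}(b), we get
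\begin{equation}\label{zeta}
\phi(\nu)=\kappa(1-z)\sqrt b,\qquad\theta(\nu)\le\big(\tfrac32-\sqrt{r_2z}\,\big)\sqrt b .
\end{equation}
If $r_2z>9/4$, condition (a) holds. Otherwise $z\le3/4$, so $\phi(\nu)>0$, and by (\ref{kappa})
\[
\frac{\phi(\nu)^2}{\beta(\nu)}=\kappa^2(1-z)\ge\frac{r_2(r_2-9/4)}{r_1}\ge\frac94 .
\]
Lemma \ref{bounds}(c) now gives $\theta_1(\nu)\le\frac49\phi(\nu)$.

Finally we bound $\theta(\nu)$. If $z\le0.11$, then $\phi(\nu)^2\ge7.12\,\beta(\nu)$, and Lemma \ref{bounds}(a) gives $\theta(\nu)\le c_0\phi(\nu)$. For $0.11\le z\le1$ we have
\[
\tfrac32-\sqrt{3z}\le(1-z)/\sqrt{0.89}.
\]
Indeed, the left-hand side is convex, the right-hand side is affine, and the inequality holds at both ends; at $z=0.11$ it reads $0.925\ldots\le0.943\ldots$. With (\ref{kappa}) and (\ref{zeta}), this yields $\theta(\nu)\le\phi(\nu)/\sqrt{8\cdot0.89}=c_0\phi(\nu)$.
\end{proof}

\section{Integral points and represented integers}\label{sec3}

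In this section we turn Theorem \ref{valu} into estimates for integral points. Write $\size t=\max(1,|t|)$ for $t\in\C$, and $\size P=\max(1,|x|,|y|)$ for $P=(x,y)\in\C^2$. Implied constants may depend on $f$ and on the auxiliary polynomials and parameters chosen, but not on $P$ or $N$.

\begin{lem}\label{charts}
There is a map $\C^2\to\Gamma$, $P\mapsto\nu_P$, such that
\[
\size{f(P)}\asymp\size P^{\phi(\nu_P)}\qquad\text{and}\qquad|g(P)|\ll_g\size P^{\delta_{\nu_P}(g)}
\]
for every nonzero $g\in\Qb[x,y]$.
\end{lem}

\begin{proof}
Each boundary point of $X(\C)$ is the centre of a coordinate bidisc $|u|,|v|<1$ in which the boundary is $u=0$ or $uv=0$. Finitely many of the smaller bidiscs $|u|,|v|<1/2$ cover the boundary. Their complement is bounded in $\C^2$, and there we set $\nu_P=\nu_0$. Assign every other $P$ to one of these smaller bidiscs containing it.

Suppose the boundary in that chart consists of $E=\{u=0\}$ and $E'=\{v=0\}$. Put $\ell=-b_E\log|u(P)|-b_{E'}\log|v(P)|$. Let $\nu_P$ be the monomial valuation with weights $-\log|u(P)|/\ell$ and $-\log|v(P)|/\ell$. The maps $X\to\gp^2$ and $X\to\gp^1$ are morphisms, and they pull back the hyperplanes at infinity to $L$ and $F$. Hence $\size P\asymp\exp(\ell)$ and $\size{f(P)}\asymp\exp(\ell\phi(\nu_P))$.

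The exponents in the Laurent expansion of $g$ have finitely many minimal elements $(i,j)$. So $g$ is a finite sum of the corresponding monomials $u^iv^j$, multiplied by holomorphic functions that are bounded on the smaller bidisc. Each of these monomials has absolute value at most $\exp(\ell\delta_{\nu_P}(g))$ at $P$. Since $\phi(\nu)$ and $\delta_\nu(g)$ are bounded on $\Gamma$, the estimates follow.

If the boundary in the chart is just $E=\{u=0\}$, take $\ell=-b_E\log|u(P)|$ and $\nu_P=E$, and argue in the same way.
\end{proof}

\begin{teo}\label{count}
Let $f\in\Z[x,y]$ satisfy {\rm(\ref{H})}.
\begin{itemize}
\item[(a)] There are a plane curve $W$ and a constant $C_0$ such that $\size P\ll\size{f(P)}^{C_0}$ for all $P\in\Z^2\setminus W$.
\item[(b)] There are a finite set $\Sigma\subset\Z$ and an integer $d$ with the following property. The number of points $P\in\Z^2$ with $|f(P)|\le N$ and $f(P)\notin\Sigma$ that lie on no section of degree at most $d$ is $O(N^{7/8})$.
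\end{itemize}
\end{teo}

\begin{proof}
Fix $c$ with $c_0<c<3/8$. By Theorem \ref{valu}, continuity and compactness, $\Gamma$ is covered by finitely many open sets $U$, each of one of the following two kinds.
\begin{itemize}
\item[(I)] There are a frame $(g_j)$ and $\rho>0$ such that $\sum_j\delta_\nu(g_j)<-\rho$ on $U$.
\item[(II)] The function $\phi$ has a positive lower bound on $U$. Moreover, there are a frame $(g_j)_{j\le s}$, a fibre frame $(h_j)_{j\le s'}$ and real numbers $a_j,a_j'$ such that, on $U$,
\[
\delta_\nu(g_j)<a_j\phi(\nu),\quad\delta_\nu(h_j)<a_j'\phi(\nu),\quad\sum a_j=c\,\tau(s),\quad\sum a_j'=\frac12\binom{s'}2 .
\]
\end{itemize}
In both cases, let $(g_j^*)$ be a basis in $\Z[x,y]$ of the span of $(g_j)$.

We recall the subspace theorem \cite{schmidt}. Let $\ell_1,\dots,\ell_s$ be independent linear forms in $s$ variables with algebraic coefficients, and let $\rho'>0$. Then the nonzero $\mathbf z\in\Z^s$ with $\prod|\ell_j(\mathbf z)|\le|\mathbf z|^{-\rho'}$ lie in finitely many proper rational subspaces.

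Let $U$ be of kind (I), and let $P\in\Z^2$ have $\nu_P\in U$. The numbers $g_j(P)$ are fixed independent linear forms in the integer vector $\mathbf z=(g_j^*(P))_j$. By Lemma \ref{charts}, $\prod|g_j(P)|\ll\size P^{-\rho}$, while $|\mathbf z|\ll\size P^{O(1)}$. Thus, with finitely many exceptions, $P$ is a zero of one of finitely many nonzero linear combinations of the $g_j^*$. Let $W$ be a curve containing all these points, for all $U$ of kind (I).

Every $P\in\Z^2\setminus W$ has $\nu_P$ in a set of kind (II), where $\phi$ is bounded away from zero. So (a) follows from Lemma \ref{charts}.

We turn to (b). Let $d$ bound the degrees of $W$ and of all the $g_j$. Let $\Sigma$ consist of the integers $n$ for which one of the following holds: $f-n$ is reducible over $\C$; the fibre $f=n$ contains a component of $W$; one of the chosen fibre frames is dependent modulo $f-n$. This is a finite set.

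Consider a geometrically irreducible plane curve $C$ over $\Q$ that is not a section. It is of exactly one of three types:
\begin{itemize}
\item \emph{Type 0}: $f$ is constant on $C$.
\item \emph{Type 1}: $\Q(C)=\Q(f)$. Then one of the coordinates $h\in\{x,y\}$ satisfies $b(f)h=a(f)$ on $C$, where $a,b\in\Z[t]$ are coprime in $\Q[t]$ and $\deg b\ge1$. The degrees of $a$ and $b$ are at most $\deg C$.
\item \emph{Type 2}: $f$ has degree at least two on $C$. Then one of the coordinates $h\in\{x,y\}$ is not in the subfield $\Q(f)$ of $\Q(C)$.
\end{itemize}
On a curve of type 1, $f$ is injective, and every integral point $P$ satisfies
\begin{equation}\label{res}
b(f(P))\ \text{ divides the nonzero integer }\ \mathrm{Res}(a,b).
\end{equation}

\emph{Step 1: the points on $W$.} A component of $W$ that is not defined over $\Q$ has finitely many rational points. The components of type 0 are excluded by $\Sigma$. Those of type 1 have finitely many integral points, by (\ref{res}). Those of type 2 contribute $O(N^{1/2}\log N)$ points, by the quantitative form of Hilbert's irreducibility theorem \cite[Chapter 13]{serre}.

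It is now enough to fix $U$ of kind (II) and to prove, for large $N$, that $|S|\ll N^{7/8}$. Here $S$ is the set of $P\in\Z^2$ that lie on no section of degree at most $d$ and satisfy
\[
\nu_P\in U,\qquad N/2<|f(P)|\le N,\qquad f(P)\notin\Sigma .
\]
Indeed, (b) then follows by summing over dyadic ranges. By Lemma \ref{charts}, after enlarging $C_0$ if necessary, the points of $S$ satisfy
\begin{equation}\label{sizes}
\size P\ll N^{C_0},\qquad|g_j(P)|\ll N^{a_j},\qquad|h_j(P)|\ll N^{a_j'} .
\end{equation}

Fix $\varepsilon>0$ with $c+4\varepsilon\le3/8$, and put
\[
k=\lceil c/\varepsilon\rceil+1,\qquad l=\lceil1/(2\varepsilon)\rceil+1\ge k .
\]
Let $\mathcal P$ be a set of $M$ primes in $[N^\varepsilon,2N^\varepsilon]$. The constant $M>l$ will be fixed in Step 4. Let $\mathcal Q$ be the set of products of $k$ distinct primes of $\mathcal P$. It has $O(1)$ elements, and each $q\in\mathcal Q$ satisfies $N^{c+\varepsilon}\le q\ll N^{c+2\varepsilon}$.

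\emph{Step 2: auxiliary curves.} Let $q\in\mathcal Q$, and let $P_1,\dots,P_s\in S$ be congruent to one another modulo $q$. The integer $\Delta=\det(g_j^*(P_i))$ is a constant multiple of $\det(g_j(P_i))$. So $|\Delta|\ll N^{c\tau(s)}$ by (\ref{sizes}).

Write $P_i=P_1+q\mathbf v_i$ and expand each $g_j^*$ at $P_1$. The Cauchy--Binet formula expresses $\Delta$ as a sum over sets of $s$ distinct monomials. Each term is divisible by $q$ raised to the sum of their degrees. Hence $q^{\tau(s)}$ divides $\Delta$, and so $\Delta=0$ for large $N$.

Consequently, for each residue class modulo $q$, some nonzero rational combination of the $g_j^*$ vanishes at all the points of $S$ in that class. Choose one for each class. Denote by $Y_q(P)$ the curve so attached to the class of $P$. It contains $P$ and has degree at most $d$.

\emph{Step 3: comparison of the moduli.} Call $q,q'\in\mathcal Q$ adjacent if they share $k-1$ primes. Discard the points $P\in S$ that are singular on the reduced curve $Y_q(P)\cup Y_{q'}(P)$ for some adjacent pair. This curve depends only on the class of $P$ modulo $\mathrm{lcm}(q,q')$, and it has $O(1)$ singular points. So we have discarded $O(N^{2c+6\varepsilon})$ points.

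Any two elements of $\mathcal Q$ are joined by a chain of adjacent ones. Hence, for each remaining point $P$, there is a single geometrically irreducible curve $C_P$ through $P$ such that
\begin{equation}\label{common}
C_P\ \text{ is a component of }\ Y_q(P)\ \text{ for every }q\in\mathcal Q .
\end{equation}
It is smooth at $P$, and it is defined over $\Q$ by uniqueness. It is not a section, by the definition of $S$.

There are $O(N^{2c+4\varepsilon})$ different curves $C_P$. So we may also discard the points $P$ for which $C_P$ contains at most $d^2+2d$ points of $S$.

Suppose that $C=C_P$ is of type 1. Normalize $(a,b)$ so that the coefficients have no common factor. Consider the linear equations $b'(f(P'))h(P')=a'(f(P'))$ at $2d+1$ points $P'\in C\cap S$, where the unknown polynomials $a',b'$ have degree at most $\max(\deg a,\deg b)$. For any solution, $a'b-ab'$ has more than $2d$ roots, so $(a',b')$ is proportional to $(a,b)$. By Cramer's rule and (\ref{sizes}), the coefficients of $a$ and $b$, and hence $\mathrm{Res}(a,b)$, are bounded by $N^{O(1)}$. By (\ref{res}) and the divisor bound, $C$ has $O(N^\varepsilon)$ integral points. Thus the curves of type 1 contribute $O(N^{2c+5\varepsilon})$ points in all.

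\emph{Step 4: curves of types 0 and 2.} Let $R\in\Z[x,y]$ be a primitive equation of $C=C_P$. By B\'ezout's theorem, $R$ is, up to a scalar, the only polynomial of degree at most $\deg C$ vanishing on $C\cap S$. Cramer's rule bounds its coefficients by $N^{O(1)}$. So one of the partial derivatives of $R$ at $P$ is a nonzero integer of absolute value at most $N^{C_1}$, where $C_1$ depends only on $d$ and $C_0$.

That integer has at most $C_1/\varepsilon$ prime factors in $\mathcal P$. We fix $M>l+C_1/\varepsilon$. Then there is a product $Q$ of $l$ distinct primes of $\mathcal P$ such that $P$ is a smooth point of $R=0$ modulo each of them. Note that $N^{1/2+\varepsilon}\le Q\ll N^{1/2+2\varepsilon}$. We claim that
\begin{equation}\label{few}
\text{only $O(1)$ points of $C\cap S$ are congruent to $P$ modulo $Q$.}
\end{equation}

To prove this, we choose polynomials $u_1,\dots,u_n\in\Z[x,y]$, of bounded number and degree, that are linearly independent on $C$ and satisfy
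\begin{equation}\label{det}
|\det(u_j(P_i))|\ll N^{\frac{1+\varepsilon}2\binom n2}\qquad\text{for all }P_1,\dots,P_n\in S .
\end{equation}
In type 0, $C$ is a whole fibre over an integer outside $\Sigma$, and we take $h_1,\dots,h_{s'}$. In type 2, we take the $n=2m$ polynomials $f^i$ and $f^ih$, $0\le i<m$. Their determinant is $O(N^{m(m-1)+C_0m})$, so (\ref{det}) holds once $m$ is fixed with $\varepsilon(2m-1)\ge2C_0$.

Let $p$ be a prime factor of $Q$. By Hensel's lemma, the points of $C(\Z_p)$ congruent to $P$ modulo $p$ are parametrized by a pair of series in $\Z_p[[z]]$, with $z\in p\Z_p$. On them, each $u_j$ is also a series in $\Z_p[[z]]$. Expanding as in Step 2, we see that the determinant at $n$ such points is divisible by $p^{0+1+\dots+(n-1)}$.

So, for points of $C\cap S$ congruent to $P$ modulo $Q$, the determinant in (\ref{det}) is divisible by $Q^{\binom n2}$. It must vanish for large $N$. Hence a nonzero combination of the $u_j$ vanishes at all these points. It does not vanish identically on $C$, and B\'ezout's theorem gives (\ref{few}).

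We can now count the remaining points. For each of them, write $Q=qq'$ with $q\in\mathcal Q$. There are $O(1)$ possibilities for $(q,q')$, and $q^2$ for the class of $P$ modulo $q$. By (\ref{common}), these data leave $O(1)$ possibilities for $C_P$. A primitive polynomial of degree at most $d$ has at most $dp$ zeros modulo a prime $p$, so there are then $O(q')$ possibilities for the class of $P$ modulo $q'$. By (\ref{few}), the number of remaining points is
\[
\ll\max\,q^2q'=\max\,qQ\ll N^{1/2+c+4\varepsilon}\le N^{7/8}.
\]
Since $2c+6\varepsilon<3/4$, the points set aside in Step 3 also satisfy this bound.
\end{proof}

Next we characterize the polynomials satisfying (\ref{H}) that represent many integers.

\begin{teo}\label{equiv}
Let $f\in\Z[x,y]$ satisfy {\rm(\ref{H})}. The following are equivalent:
\begin{itemize}
\item[(a)] $f(\Z^2)$ contains a residue class $n_0+m\Z$ with $m\ge1$.
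\item[(b)] $f(\Z^2)$ has positive upper density in $\Z$.
\item[(c)] The number of elements of $f(\Z^2)\cap[-N,N]$ is not $O(N^{7/8})$.
\item[(d)] Some section of $f$ passes through a point of $\Z^2$.
\item[(e)] There are an automorphism $\Phi$ of $\A^2_\Q$ and $g\in\Q[x,y]$ such that $f\circ\Phi=x+y\,g(x,y)$ and the curve $\Phi(\{y=0\})$ meets $\Z^2$.
\end{itemize}
\end{teo}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c). Theorem \ref{count}(b) shows that (c) implies (d).

Assume (d). The integral point is $(\xi(n_0),\eta(n_0))$, where $n_0\in\Z$ is the value of $f$ at it. Let $m$ be a common denominator of the coefficients of $\xi$ and $\eta$. Then $(\xi(n),\eta(n))\in\Z^2$ for all $n\equiv n_0\pmod m$, which gives (a).

It remains to compare (d) and (e). The parametrization of a section is a closed embedding $\A^1\to\A^2$, because $f$ is a left inverse of it. By the Abhyankar--Moh theorem \cite{am}, every such embedding over $\Q$ has the form $t\mapsto\Phi(t,0)$ for an automorphism $\Phi$ of $\A^2_\Q$. Finally, the identity $f(\Phi(t,0))=t$ says exactly that $y$ divides $f\circ\Phi-x$.
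\end{proof}

Thus the positive values of such a polynomial on $\Z^2$ cannot be precisely the primes, the squarefree numbers or the sums of two squares. Each of these sets is large enough for (c), and none contains an infinite arithmetic progression. In positive genus, the set of values can be described more precisely.

\begin{cor}\label{genus}
Assume {\rm(\ref{H})}, and suppose that the general fibre has positive genus. Then $f(\Z^2)$ is the union of finitely many residue classes, possibly none, and a set with $O(N^{7/8})$ elements in $[-N,N]$. In particular, it has a rational natural density. Moreover, no rational multiple of $f$ induces a bijection $\Z^2\to\Z$.
\end{cor}

\begin{proof}
The closures in $X$ of the sections of degree at most $d$ fall into finitely many classes of $\mathrm{Pic}(X)$. Two different sections in the same class would cut out two different, linearly equivalent points on a general fibre. This is impossible in positive genus. So these sections are finite in number.

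The values of $f$ at their integral points form a periodic set $\Pi\subset\Z$. Theorem \ref{count}(b) now gives the description of $f(\Z^2)$.

Suppose that $f$ maps $\Z^2$ bijectively onto $m\Z$. Then $m\Z\setminus\Pi$ is periodic and has density zero, so it is empty. Hence any lattice point outside our finitely many sections has the same value as a point on one of them. This contradicts injectivity.
\end{proof}

\begin{rem}\label{limits}
With two places at infinity, both parts of Theorem \ref{count} are false: part (a) fails for $x^2-2y^2$, and part (b) fails for $x^2+y^2$. With one place, part (a) for $y^2-x^3$ would be a weak form of Hall's conjecture. We do not know whether conditions (b) and (d) of Theorem \ref{equiv} are equivalent for every polynomial with one or two places at infinity.

The exponent $7/8$ is probably not optimal. Irreducible binary cubic forms show that it cannot be replaced by a number smaller than $2/3$. Our constants are ineffective, because of the subspace theorem.
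\end{rem}

The last example shows that the results apply to polynomials about which the leading form says nothing.

\begin{exa}
Put $u=y^2-x^3-x-1$ and
\[
f=u^3-2y=(y^2-x^3-x-1)^3-2y .
\]
The leading form of $f$ is $-x^9$. Eliminating $y=(u^3-t)/2$, we see that the fibre $f=t$ is isomorphic to the plane curve
\begin{equation}\label{fibre}
4(x^3+x+1+u)=(u^3-t)^2
\end{equation}
in the coordinates $(x,u)$.

This curve is irreducible for every $t$. Otherwise (\ref{fibre}) would have a root $x\in\C[u]$ of degree two. The coefficients of $u^5$ and $u^4$ would force that root to be a multiple of $u^2$, and then the coefficients of $u$ would disagree. The curve has three places at infinity, given by $x\sim\zeta u^2$ with $4\zeta^3=1$. So (\ref{H}) holds. One of these places is real, so every real fibre is unbounded. The three places are conjugate, so Runge's method does not apply.

A section would give a solution $x,u\in\Q[t]$ of (\ref{fibre}). If $u$ is constant, the right-hand side has degree two, while the degree of the left-hand side is a multiple of three. If $u$ is not constant, the leading coefficients show that $4$ is a cube in $\Q$. Hence $f$ has no sections.

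By Siegel's theorem, each fibre has finitely many integral points. Theorem \ref{count} therefore shows that the inequality
\[
\big|(y^2-x^3-x-1)^3-2y\big|\le N
\]
has $O(N^{7/8})$ integer solutions. In particular, almost no integer is a value of $f$.
\end{exa}

\end{document}
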